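\documentclass{article}
\usepackage{mathtools,amssymb,amsthm,esint,enumerate,hyperref}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}

\title{The $L^p$ Neumann problem is not stable under small Carleson perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
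For $n\ge3$ and $p>n-1$ we construct a symmetric elliptic operator on a convex domain in $\R^n$ whose Neumann problem is solvable in $L^q$ for all $2\le q<\infty$, but becomes unsolvable in $L^p$ after an arbitrarily small smooth and compactly supported change of the coefficients. Hence the additional solvability hypothesis in the Kenig--Pipher perturbation theorem cannot be dropped, and Neumann solvability does not imply Poisson--Neumann solvability. For coefficients with small mean oscillation near the boundary of a chord-arc domain, we prove that these two properties are equivalent.
\end{abstract}

\tableofcontents

\section{Introduction}

This article asks whether solvability of the $L^p$ Neumann problem for $L=-\Div(A\nabla\cdot)$ is an open condition on the matrix $A$. We show that it is not, and we identify a class of coefficients for which the obstruction disappears. The size of a perturbation $B$ is measured by the usual Carleson norm
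\begin{equation}\label{eq:carleson}
\|B\|_{\mathcal C}^2:=\sup_{\xi\in\partial\Omega,\ 0<r<\diam\Omega}\ \frac1{r^{n-1}}\int_{\Omega\cap B(\xi,r)}\ \sup_{B(X,\delta(X)/4)}|B|^2\,\frac{dX}{\delta(X)},
\end{equation}
where $\delta$ is the distance to $\partial\Omega$. The boundary value problems are defined in Section \ref{sec:bvp}.

For the Dirichlet problem the answer is classical. By work of Dahlberg \cite{Da} and of Fefferman, Kenig and Pipher \cite{FKP}, small perturbations preserve $L^p$ solvability, and perturbations of finite norm preserve solvability for some exponent. Kenig and Pipher \cite{KP} proved the corresponding results for the Regularity problem. They also treated small perturbations of the Neumann problem, but under a second hypothesis: the Regularity problem has to be solvable with the same exponent $p$. This entails solvability of the adjoint Dirichlet problem in $L^{p'}$.

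Two recent papers address the limitations of their theorem. Mourgoglou \cite{Mo} showed that a \emph{large} Carleson perturbation of the Laplacian can destroy Neumann solvability for every exponent. Feneuil and Li \cite{FL2} showed that the Poisson--Neumann problem, which they introduced in \cite{FL1}, is stable under \emph{small} perturbations as soon as the elliptic measure is in $A_\infty$. Poisson--Neumann solvability in $L^{p'}$ for $L^*$ implies Neumann solvability in $L^p$ for $L$. As they point out, the known results do not give a perturbation theorem for the Neumann problem by itself, and they know no example that separates the two problems. Our main result settles both points.

\begin{thm}\label{thm:main}
Let $n\ge3$ and $n-1<p<\infty$. There are a bounded convex domain $\Omega\subset\R^n$, a symmetric elliptic matrix $A_0$ with $\|A_0-I\|_{\mathcal C}<\infty$, a symmetric matrix $B\in C_c^\infty(\Omega)$ and $\eta_0>0$ such that the operators $L_\eta:=-\Div((A_0+\eta B)\nabla\cdot)$ have the following properties.
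\begin{enumerate}[(a)]
\item $(N)^{L_0}_q$ is solvable for every $2\le q<\infty$.
\item If $0<|\eta|<\eta_0$, then $(N)^{L_\eta}_q$ is solvable for no $q\in[p,\infty)$.
\end{enumerate}
\end{thm}

In $\R^3$ this covers every $p>2$. The perturbation $\eta B$ vanishes near the boundary, and it tends to zero both in the norm \eqref{eq:carleson} and in every $C^k$.

\begin{cor}\label{cor:PN}
The elliptic measure of $L_0=L_0^*$ is in $A_\infty(\sigma)$ and $(N)^{L_0}_p$ is solvable, but the Poisson--Neumann problem $(PN)^{L_0^*}_{p'}$ is not.
\end{cor}

The example rests on the failure of unique continuation. It has a singular solution near one boundary point, which no Neumann datum can produce but which an interior perturbation does produce. This cannot happen if the coefficients are close to constants on small boundary balls. Put
\[
\osc(A;\xi,r):=\fint_{\Omega\cap B(\xi,r)}\Big|A-\fint_{\Omega\cap B(\xi,r)}A\Big|,\qquad
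\osc(A):=\limsup_{r\to0}\sup_{\xi\in\partial\Omega}\osc(A;\xi,r).
\]

\begin{thm}\label{thm:positive}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded chord-arc domain. There is $\eps_0>0$, depending only on $\Omega$ and the ellipticity constant, such that if $\osc(A)<\eps_0$ and $1<p<\infty$, then $(N)^L_p$ is solvable if and only if $(PN)^{L^*}_{p'}$ is solvable.
\end{thm}

The matrix need not be symmetric, and every elliptic $A\in C(\overline\Omega)$ is allowed. Together with the results of Feneuil and Li recalled in Proposition \ref{prop:FL}, the theorem immediately gives the following.

\begin{cor}\label{cor:positive}
In the setting of Theorem \ref{thm:positive}, let $(N)^L_p$ be solvable. Then $(N)^L_q$ is solvable for all $1<q<p_1$ and some $p_1>p$. If the elliptic measure of $L^*$ is in $A_\infty(\sigma)$, then $(N)_p$ is also solvable for $-\Div((A+B)\nabla\cdot)$ whenever $\|B\|_{\mathcal C}$ is sufficiently small.
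\end{cor}

We do not decide whether Theorem \ref{thm:main} extends to $p\le n-1$, nor whether the $A_\infty$ condition is needed in Corollary \ref{cor:positive}.

\subsection{Relation to earlier methods}

Solutions that vanish on an open set were constructed by Pli\'s \cite{Pl} and, in divergence form, by Miller \cite{Mi}. Filonov \cite{Fi} used such a construction to obtain a compactly supported eigenfunction. Lemma \ref{lem:cascade} is a version of their argument. We use it to shield two highly conducting wires that run into a boundary point. The resulting solution acts as a dual singular function, as in the work of Maz'ya and Plamenevskii on conical points. It gives a favourable sign to the only uncontrolled term in an energy inequality of Saint-Venant type (cf.\ \cite{To}).

The main step towards Theorem \ref{thm:positive} is a local reverse H\"older inequality. For the Laplacian on Lipschitz domains and $p>2$, Kim and Shen \cite{KS} proved that such an inequality is equivalent to $(N)_p$. For general coefficients, the known passage from $(N)_p$ to the Poisson--Neumann problem uses the Dirichlet problem in $L^{p'}$ \cite{FL1}. We replace this hypothesis by Runge approximation. Its duality with unique continuation is due to Lax \cite{La} and Malgrange; see \cite{RS} for a quantitative form.

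\subsection{Plan of the article}

Section \ref{sec:prelim} fixes notation and collects the results we quote. Sections \ref{sec:main} and \ref{sec:positive} prove Theorems \ref{thm:main} and \ref{thm:positive} and are independent of each other. Each first deduces the theorem from a few lemmas and then proves these. The Pli\'s--Miller construction is in the appendix.

\section{Notations and Preliminaries}\label{sec:prelim}

\subsection{Basic definitions}

Throughout, $\Omega\subset\R^n$, $n\ge3$, is a bounded chord-arc domain: it has interior and exterior corkscrew balls and Harnack chains, and $\sigma=\mathcal H^{n-1}|_{\partial\Omega}$ is Ahlfors regular. Bounded convex domains are of this kind. For $\xi\in\partial\Omega$ we write $T(\xi,r)=\Omega\cap B(\xi,r)$ and $\Delta(\xi,r)=\partial\Omega\cap B(\xi,r)$, or just $T_r$ and $\Delta_r$. We set $M_sg=(M|g|^s)^{1/s}$, where $M$ is the Hardy--Littlewood maximal operator on $\partial\Omega$. An elliptic matrix is real, measurable, bounded and uniformly positive definite.

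Fix a system of dyadic cubes $Q$ on $\partial\Omega$, with side lengths $l(Q)$. For a large geometric constant $K$ we have $\diam Q\le Kl(Q)$, and the Whitney regions
\[
U_Q:=\{Y\in\Omega;\ \dist(Y,Q)\le Kl(Q),\ \delta(Y)\ge l(Q)/K\}
\]
cover $\Omega$. With $[f]_Q:=(l(Q)^{-n}\int_{U_Q}|f|^2)^{1/2}$ we define
\[
Nf(x):=\sup_{Q\ni x}\,[f]_Q,\qquad \cA f(x):=\sum_{Q\ni x}l(Q)[f]_Q .
\]
We write $N_r$ if the supremum is restricted to $l(Q)\le r$, and $N_r^\rho$ if it is restricted to $\rho\le l(Q)\le r$. By the usual change of aperture, the $L^p$ norms of $Nf$ and $\cA f$ are equivalent to those of the conical functionals $\mathcal N^2(f)$ and $\cA^2_1(\delta f)$ of \cite{FL2}. For $1<p<\infty$ we have the duality
\begin{equation}\label{eq:duality}
\|Nf\|_{L^p(\sigma)}\approx\sup\Big\{\Big|\int_\Omega f\cdot h\Big|;\ h\in L_c^\infty(\Omega),\ \|\cA h\|_{L^{p'}(\sigma)}\le1\Big\},
\end{equation}
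see \cite{KP,HR,FL1}.

\subsection{Boundary value problems}\label{sec:bvp}

For $g\in L^\infty(\sigma)$ with mean zero, $u_g\in W^{1,2}(\Omega)$ denotes the solution, unique up to constants, of
\begin{equation}\label{eq:weak}
\int_\Omega A\nabla u\cdot\nabla\varphi=\int_{\partial\Omega}g\varphi\,d\sigma\qquad\text{for all }\varphi\in W^{1,2}(\Omega).
\end{equation}
If $u$ is only in $W^{1,2}(\Omega\cap B(X,r))$ and \eqref{eq:weak} holds for those $\varphi$ that are compactly supported in $B(X,r)$, we call $u$ a solution in $\Omega\cap B(X,r)$ with Neumann data $g$. For $F\in L^2(\Omega;\R^n)$, we let $v_F\in W^{1,2}(\Omega)$ be the solution with mean zero in $\Omega$ of the adjoint problem
\begin{equation}\label{eq:adjoint}
\int_\Omega A\nabla\varphi\cdot\nabla v=\int_\Omega F\cdot\nabla\varphi\qquad\text{for all }\varphi\in W^{1,2}(\Omega).
\end{equation}

\begin{defin}[$(N)^L_p$]
The Neumann problem $(N)^L_p$ is solvable if $\|N(\nabla u_g)\|_p\lesssim\|g\|_p$ for all $g\in L^\infty(\sigma)$ with mean zero.
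\end{defin}

\begin{defin}[$(PN)^{L^*}_{p'}$]
The Poisson--Neumann problem $(PN)^{L^*}_{p'}$ is solvable if $\|Nv_F\|_{p'}\lesssim\|\cA F\|_{p'}$ for all $F\in L_c^\infty(\Omega;\R^n)$.
\end{defin}

\begin{prop}[Feneuil and Li]\label{prop:FL}
Let $1<p<\infty$ and let $(PN)^{L^*}_{p'}$ be solvable.
\begin{enumerate}[(i)]
\item There is $p_1>p$ such that $(N)^L_q$ is solvable for $1<q<p_1$.
\item If the elliptic measure of $L^*$ is in $A_\infty(\sigma)$ and $\|B\|_{\mathcal C}$ is sufficiently small, then $(PN)_{p'}$ is solvable for the adjoint of $-\Div((A+B)\nabla\cdot)$.
\end{enumerate}
\end{prop}

Part (i) is contained in \cite[Propositions 1.17, 1.18 and Corollary 1.21]{FL1}, and part (ii) is \cite[Theorem 1.14]{FL2}. We use them only for the corollaries and for the ``if'' part of Theorem \ref{thm:positive}.

\subsection{Properties of solutions}

The next two estimates are standard in chord-arc domains (cf.\ \cite{FL1,HS}). For $K$ large enough, $m\in\{1,2\}$ and $c=\fint_{T_r}u$, the Poincar\'e and trace inequalities read
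\begin{equation}\label{eq:poincare}
\Big(\fint_{T_r}|u-c|^m\Big)^{1/m}+\Big(\fint_{\Delta_r}|u-c|^m\,d\sigma\Big)^{1/m}\lesssim r\Big(\fint_{T_{Kr}}|\nabla u|^m\Big)^{1/m}.
\end{equation}
If $X\in\overline\Omega$ and $u$ is a solution for $L$ or $L^*$ in $\Omega\cap B(X,2r)$ with zero Neumann data, then the Caccioppoli and De Giorgi--Nash--Moser estimates give, for some $\gamma>0$,
\begin{equation}\label{eq:moser}
\sup_{\Omega\cap B(X,r)}|u|+r^\gamma[u]_{C^\gamma(\Omega\cap B(X,r))}+r\Big(\fint_{\Omega\cap B(X,r)}|\nabla u|^2\Big)^{1/2}\lesssim\fint_{\Omega\cap B(X,2r)}|u|.
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Structure of the proof of Theorem \ref{thm:main}}

Fix $\lambda\in(0,1)$ with $p(1-\lambda)>n-1$, and set
\[
\kappa:=n-2+\lambda>1,\qquad s:=\frac{2(n-1)}n<2 .
\]
We write points as $(y,z)\in\R^{n-1}\times\R$. For a small $\eps>0$ we take a bounded convex domain $\Omega$, smooth away from the origin, which agrees with the cone $\{|y|<\eps z\}$ in $\{z\le3\}$. For $0<z<2$ let $\ell(z):=\min(z,2-z)$. In this subsection implicit constants may depend on $\eps$.

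The first lemma provides the operator, together with a solution that blows up at the origin and vanishes near every other boundary point.

\begin{lemma}\label{lem:Z}
For all small $\eps$ there are a nonempty open set $\cK\subset\{0<z<2,\ |y|<\eps\ell(z)/2\}$, a symmetric elliptic matrix $A_0$ and a locally Lipschitz weak solution $Z$ of $L_0Z=0$ in $\Omega$ such that
\begin{enumerate}[(i)]
\item $A_0=I$ and $Z=0$ in $\Omega\setminus\cK$;
\item $\nabla Z\ne0$ almost everywhere in $\cK$;
\item $|Z|+z|\nabla Z|\lesssim z^{-\kappa}$.
\end{enumerate}
\end{lemma}

The function $Z$ imposes a constraint on every other solution.

\begin{lemma}\label{lem:identity}
Let $B\in C_c^\infty(\Omega)$ be a symmetric matrix, and let $u\in W^{1,2}(\Omega)$ solve $L_\eta u=0$. Let $\chi=\chi(z)$ be Lipschitz, zero near $z=0$, and equal to $1$ on the support of $\eta B$. Then for every constant $c$
\[
\int_\Omega\big(ZA_0\nabla u-(u-c)A_0\nabla Z\big)\cdot\nabla\chi=-\eta\int_\Omega B\nabla u\cdot\nabla Z .
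\]
\end{lemma}

\begin{proof}
The set $\overline\cK\cap\operatorname{supp}\chi$ is compact in $\Omega$. So we may test the equation for $u$ with $\chi Z$ and the equation for $Z$ with $\chi(u-c)$. Subtract the results and use the symmetry of $A_0$.
\end{proof}

For $\eta=0$ the right side vanishes, and this leads to the key estimate.

\begin{lemma}\label{lem:energy}
If $\eps$ is small enough, then the solutions $u_g$ for the operator $L_0$ constructed in Lemma \ref{lem:Z} satisfy
\[
\frac1{R^n}\int_{T(0,R)}|\nabla u_g|^2\lesssim M_sg(x)^2\qquad\text{for all }x\in\partial\Omega\text{ and }R>|x| .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\cK$ lies in a single nontangential cone, so $\|A_0-I\|_{\mathcal C}<\infty$.

(a) Let $u=u_g$ and $2\le q<\infty$. For $x\in\partial\Omega\setminus\{0\}$ put $r_x=c_0|x|$, with $c_0$ so small that $B(x,10Kr_x)$ misses $\cK$. If $x\in Q$ and $l(Q)\ge r_x/2$, then $U_Q\subset T(0,Cl(Q))$, and Lemma \ref{lem:energy} gives $[\nabla u]_Q\lesssim M_sg(x)$.

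In $T(x,10Kr_x)$ the function $u$ is harmonic, and the boundary is uniformly smooth at the scale $r_x$. We therefore have the classical local estimate
\[
\fint_{\Delta(x,r_x)}N_{r_x}(\nabla u)^q\lesssim\fint_{\Delta(x,10Kr_x)}|g|^q+\Big(\fint_{T(x,10Kr_x)}|\nabla u|^2\Big)^{q/2}.
\]
Indeed, one subtracts the solution of an $L^q$ Neumann problem \cite{FJR} in a smooth subdomain, with the same data near $x$, and the remainder is smooth up to the boundary there. By Lemma \ref{lem:energy}, the last term is at most $C\inf_{\Delta(x,r_x)}(M_sg)^q$. Summing over a cover of $\partial\Omega\setminus\{0\}$ by such balls with bounded overlap, we obtain
\[
\|N(\nabla u)\|_q\lesssim\|g\|_q+\|M_sg\|_q\lesssim\|g\|_q ,
\]
because $q>s$.

(b) Fix any nonzero $g\in L^\infty(\sigma)$ with mean zero, and let $u_0$ be the corresponding solution for $L_0$. If $\nabla u_0$ vanished almost everywhere in $\cK$, then $A_0\nabla u_0=\nabla u_0$ in $\Omega$. Then $u_0$ would be harmonic and constant on an open set, which is impossible since $g\neq0$. By Lemma \ref{lem:Z}(ii), the symmetric part of $\nabla u_0\otimes\nabla Z$ is therefore nonzero on a set of positive measure. Choose a symmetric $B\in C_c^\infty(\Omega)$ with $\int B\nabla u_0\cdot\nabla Z\ne0$.

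Let $u_\eta$ be the solution for $L_\eta$ with datum $g$. Since $\|\nabla u_\eta-\nabla u_0\|_2=O(|\eta|)$, we have
\[
m_\eta:=\Big|\eta\int_\Omega B\nabla u_\eta\cdot\nabla Z\Big|>0\qquad\text{for }0<|\eta|<\eta_0 .
\]
For small $r$ let $V_r=\{r<z<2r,\ |y|<\eps z/2\}$. Apply Lemma \ref{lem:identity} with $c=\fint_{V_r}u_\eta$ and with $\chi$ rising linearly from $0$ to $1$ on $[r,2r]$. Lemma \ref{lem:Z}(iii) and the Poincar\'e inequality yield
\[
m_\eta\lesssim r^{n-1-\kappa}\Big(\fint_{V_r}|\nabla u_\eta|^2\Big)^{1/2}=r^{1-\lambda}\Big(\fint_{V_r}|\nabla u_\eta|^2\Big)^{1/2}.
\]
Boundedly many regions $U_Q$ with $l(Q)\approx r$ cover $V_r$. Hence $N(\nabla u_\eta)\gtrsim m_\eta r^{\lambda-1}$ on one of these cubes, and
\[
\|N(\nabla u_\eta)\|_p^p\gtrsim m_\eta^p\,r^{\,n-1-p(1-\lambda)}\longrightarrow\infty\qquad\text{as }r\to0.
\]
Thus $N(\nabla u_\eta)$ lies in no $L^q(\sigma)$ with $q\ge p$.
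\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PN}]
As $L_0$ is a Carleson perturbation of the Laplacian on a Lipschitz domain, its elliptic measure is in $A_\infty(\sigma)$ by \cite{FKP}. If $(PN)^{L_0^*}_{p'}$ were solvable, Proposition \ref{prop:FL} would give $(N)^{L_\eta}_p$ for small $\eta$. This contradicts Theorem \ref{thm:main}(b).
\end{proof}

\subsection{The shielded solution (Proof of Lemma \ref{lem:Z})}\label{sec:Z}

In this subsection and the next, constants depend only on $n$ and $\lambda$, unless they carry the subscript $\eps$.

We call two vector fields $(a,b)$ an \emph{elliptic pair} if $a\cdot b\ge c(|a|^2+|b|^2)$ almost everywhere for some $c>0$. This property survives perturbations of $a$ and $b$ that are small compared with $|a|$. Where $a\ne0$, the symmetric matrix
\begin{equation}\label{eq:matrix}
\frac{b\otimes b}{a\cdot b}+I-\frac{a\otimes a}{|a|^2}
\end{equation}
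maps $a$ to $b$, and its ellipticity constant depends only on $c$. We will therefore construct $Z$ and a divergence free field first, and the coefficients afterwards.

\medskip\noindent\emph{The cross section.} Let $\T=\R/2\pi\mathbb Z$, and let $\rho_*$ be the number from Lemma \ref{lem:cascade}. We glue a surface $\Sigma$ from four flat pieces:
\begin{itemize}
\item the \emph{body}, which is the cylinder $[-2,2]\times\T$ with coordinates $(h,\phi)$, minus the disc $h^2+\phi^2<1$;
\item two \emph{wires}, which are unit discs with coordinate $\zeta\in\R^2$, attached along $h=\pm2$;
\item the \emph{shield} $\T\times[0,\rho_*+1]$ with coordinates $(x,\rho)$, where $(x,0)$ is attached to $(h,\phi)=(\cos x,\sin x)$.
\end{itemize}
The surface $\Sigma$ is bi-Lipschitz equivalent to a closed disc. Since $\T^{n-3}\times[0,1]$ embeds in $\R^{n-2}$, there is a bi-Lipschitz embedding of $\Sigma\times\T^{n-3}$ into $B(0,1/2)\subset\R^{n-1}$. Let $\Theta$ be the unit ball of $\R^{n-1}$, equipped with the product metric on the image of this embedding and the Euclidean metric elsewhere. We denote the images of the wires, times $\T^{n-3}$, by $D_\pm$. On $\R\times\Theta$, with coordinates $(t,\theta)$, gradients, divergences and integrals refer to the product metric.

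The relations
\[
t=\int_1^z\frac{dz'}{\eps\ell(z')},\qquad y=\eps\ell(z)\theta
\]
identify $\{0<z<2,\ |y|<\eps\ell(z)\}$ with $\R\times\Theta$, and give $\ell=e^{-\eps|t|}$. The differential of $(t,\theta)\mapsto(y,z)$ is $\eps\ell$ times a matrix that is bounded together with its inverse. Hence matrices $A$ on this set correspond to matrices $\fa$ on $\R\times\Theta$ through
\begin{equation}\label{eq:change}
\int A\nabla u\cdot\nabla v\,dy\,dz=\eps^{n-2}\int_{\R\times\Theta}w\,\fa\nabla u\cdot\nabla v,\qquad w(t):=e^{-(n-2)\eps|t|}.
\end{equation}
This preserves symmetry and changes ellipticity constants by a bounded factor.

\medskip\noindent\emph{The fields.} Put
\[
\alpha(t):=e^{-\kappa\eps t},\qquad\beta:=w\alpha,\qquad k(t):=2\int_t^\infty\beta .
\]
Then $\lambda\eps\le-\beta'/\beta\le2n\eps$, and so $k\approx\beta/\eps$. With $\Psi$, $W$ and $\tau$ from Lemma \ref{lem:cascade}, define
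\begin{align*}
Z&=\pm\alpha(t)\big(2+\tfrac{\eps^2}2(1-|\zeta|^2)\big),&J&=\mp\big(\beta(t)\zeta+k(t)e_t\big)&&\text{on }\R\times D_\pm,\\
Z&=\alpha(t)h,&J&=\beta(t)e_h&&\text{over the body},\\
Z&=\alpha(\tau)\Psi,&J&=\Div\big(\beta(\tau)W\big)&&\text{over the shield}.
\end{align*}
Both are independent of the variables in $\T^{n-3}$. They vanish for $\rho\ge\rho_*$, and we extend them by zero to $\R\times\Theta$. Let $\cK$ be the interior of the part of $\R\times\Theta$ that lies over the wires, the body and $\{\rho<\rho_*\}$.

The function $Z$ is continuous across the interfaces, hence locally Lipschitz. The field $J$ is divergence free in each piece: on the wires because $k'=-2\beta$, and over the shield because $W$ is antisymmetric. Its normal components match as well. The flux density from the body into $D_\pm$ is $\pm\beta$ on both sides of the interface. The flux density from the body into the shield is $-\beta\cos x$, and by Lemma \ref{lem:cascade}(i) the normal trace from the shield at $\rho=0$ is
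\[
\partial_x(\beta W_{\rho x})+\partial_t(\beta W_{\rho t})=-\beta\cos x .
\]
Thus $\Div J=0$ on $\R\times\Theta$.

\medskip\noindent\emph{The coefficients.} We define $\fa$ so that $J=w\fa\nabla Z$. On $\R\times D_\pm$ we take the diagonal matrix with entry $k/(\kappa\eps w|Z|)$ in the direction $t$ and entry $\eps^{-2}$ in all other directions. Since $w|Z|\approx\beta$, the first entry is comparable to $\eps^{-2}$.

Over the body, $\nabla Z=\alpha(e_h-\kappa\eps he_t)$ and $J/w=\alpha e_h$. Over the shield, Lemma \ref{lem:cascade}(iii) gives
\[
\Big|\frac{\nabla Z}{\alpha(\tau)}-\nabla\Psi\Big|+\Big|\frac{J}{\beta(\tau)}-\Div W\Big|\lesssim\eps(|\Psi|+|W|)|\nabla\tau|\lesssim\eps|\nabla\Psi| ,
\]
and $\beta(\tau)\approx w(t)\alpha(\tau)$ because $\tau-t$ is bounded. For small $\eps$, it follows that $(\nabla Z,J/w)$ is an elliptic pair on these two parts of $\cK$, uniformly in $\eps$, and that $\nabla Z\neq0$ almost everywhere. There we define $\fa$ by \eqref{eq:matrix}. Outside $\cK$ we let $\fa$ correspond to $A=I$. With $\Theta_0:=\Theta\setminus(D_+\cup D_-)$ we record that
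\begin{equation}\label{eq:sizes}
\fa\approx\eps^{-2}I\ \text{ on }\R\times D_\pm,\qquad
\fa\approx I,\quad|Z|\lesssim\alpha(t),\quad|J|\lesssim\beta(t)\ \text{ on }\R\times\Theta_0 .
\end{equation}

Finally we transfer $\cK$, $Z$ and $\fa$ to $\Omega$, using \eqref{eq:change}, and set $A_0=I$ and $Z=0$ on the rest of $\Omega$. For $z\le1$ we have $\alpha=z^{-\kappa}$, which gives (iii) there. For $1\le z<2$ we have $\alpha=(2-z)^\kappa$ with $\kappa>1$, so $Z$ is Lipschitz near the interior point $(0,2)$. The field $A_0\nabla Z$ is bounded near this point and divergence free away from it. Hence it is divergence free in $\Omega$. \qed

\subsection{Decay of the energy (Proof of Lemma \ref{lem:energy})}

Let $u=u_g$. For $t<0$ and $r=e^{\eps t}$ put
\[
\Omega_r=\Omega\cap\{z<r\},\quad S_r=\partial\Omega\cap\{z<r\},\quad\cE(r)=\int_{\Omega_r}A_0\nabla u\cdot\nabla u,\quad G(r)=\|g\|_{L^s(S_r)}.
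\]
On the slice $\{t\}\times\Theta$, which corresponds to $\Omega\cap\{z=r\}$, we define
\[
\ff=\fa\nabla u\cdot e_t,\qquad e=\int_\Theta\fa\nabla u\cdot\nabla u,\qquad c=\fint_\Theta u,
\]
\[
a_\pm=\fint_{D_\pm}(u-c),\qquad F_\pm=\int_{D_\pm}\ff,\qquad F=\int_\Theta\ff .
\]
The following statements hold for almost every $t$. By \eqref{eq:change}, $\eps^{n-2}we=\eps r\cE'(r)$. Testing \eqref{eq:weak} with cut-offs in $t$, and with their products with $u$, gives
\begin{equation}\label{eq:balance}
\eps^{n-2}wF=-\int_{S_r}g\,d\sigma,\qquad
\cE(r)=\eps^{n-2}w\int_\Theta(u-c)\ff+\int_{S_r}g(u-c)\,d\sigma .
\end{equation}

By \eqref{eq:sizes} and the Poincar\'e inequalities on $\Theta$ and $D_\pm$,
\begin{gather*}
\|u-c\|_{L^2(\Theta)}+|a_\pm|+\|\ff\|_{L^2(\Theta_0)}\lesssim\sqrt e,\\
\|u-c-a_\pm\|_{L^2(D_\pm)}\lesssim\eps\sqrt e,\qquad\|\ff\|_{L^2(D_\pm)}\lesssim\eps^{-1}\sqrt e .
\end{gather*}
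Therefore $F_++F_-=F+O(\sqrt e)$, and
\begin{align}
\int_\Theta(u-c)\ff&=a_+F_++a_-F_-+O(e)\nonumber\\
&=\tfrac12(a_+-a_-)(F_+-F_-)+O\big(e+\sqrt e\,|F|\big).\label{eq:slice}
\end{align}
These estimates only bound the first term by $C\eps^{-1}e$, which is not enough. Here we use $Z$. Lemma \ref{lem:identity} with $\eta=0$ holds for all cut-offs $\chi$ and all constants, so
\[
\int_\Theta\big(wZ\,\ff-(u-c)J\cdot e_t\big)=0 .
\]
On $D_\pm$ we have $wZ=\pm\beta(2+O(\eps^2))$ and $J\cdot e_t=\mp k$. Dividing by $\beta$ and using \eqref{eq:sizes} on $\Theta_0$, we find
\[
2(F_+-F_-)+\frac k\beta\,|D_+|\,(a_+-a_-)=O(\sqrt e).
\]
Multiply by $a_+-a_-$. Since $k>0$, we obtain the one-sided bound
\[
(a_+-a_-)(F_+-F_-)\le Ce .
\]

Insert this and \eqref{eq:slice} into \eqref{eq:balance}:
\[
\cE(r)\le C\eps r\cE'(r)+C\sqrt e\,\Big|\int_{S_r}g\,d\sigma\Big|+G(r)\|u-c\|_{L^{s'}(S_r)} .
\]
Here $s'=2(n-1)/(n-2)$ and $w=r^{n-2}$. By H\"older's inequality the middle term is at most $C_\eps\sqrt{we}\,G\le\eps r\cE'+C_\eps G^2$. The sets $\Omega_r$ are dilates of one Lipschitz domain, and $c$ is an average of $u$ over a part of $\partial\Omega_r$. So the Sobolev trace inequality gives $\|u-c\|_{L^{s'}(S_r)}\le C_\eps\cE(r)^{1/2}$. After absorbing, we arrive at
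\[
\cE(r)\le C_0\,\eps\,r\cE'(r)+C_\eps G(r)^2 ,
\]
where $C_0$ does not depend on $\eps$.

We now fix $\eps$ with $C_0\eps\le1/(2n)$. Since $\cE'\ge0$, we get $(r^{-2n}\cE)'\ge-C_\eps r^{-2n-1}G^2$. Integrating from $r$ to $1$ yields
\[
\frac{\cE(r)}{r^n}\le\cE(1)+C_\eps\int_r^1\Big(\frac rR\Big)^n\,\frac{G(R)^2}{R^n}\,\frac{dR}R .
\]
Because $2(n-1)/s=n$, we have $R^{-n}G(R)^2\le C_\eps M_sg(x)^2$ whenever $|x|<R\le1$. Also $\|\nabla u\|_{L^2(\Omega)}\le C_\eps\|g\|_s\le C_\eps M_sg(x)$ for every $x$. This bounds $\cE(1)$ and settles radii larger than $1$. As $T(0,r)\subset\Omega_r$, the lemma follows. \qed

\section{Proof of Theorem \ref{thm:positive}}\label{sec:positive}

\subsection{Structure of the proof of Theorem \ref{thm:positive}}

Fix $\Lambda\ge12$, depending only on $\Omega$, with two properties for all $\xi\in\partial\Omega$ and $r\le\diam\Omega/\Lambda$. First, $B(\xi,\Lambda r/2)\setminus\Omega$ contains a ball of radius $2r$. Second, $\sigma(\Delta_{\Lambda r}\setminus\Delta_r)\ge\sigma(\Delta_r)$.

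The first lemma approximates local solutions by global ones.

\begin{lemma}\label{lem:runge}
For every $\nu>0$ there are $\eps_\nu>0$ and $C_\nu$ with the following property. Let $r\le\diam\Omega/\Lambda$ and $\osc(A;\xi,\Lambda r)\le\eps_\nu$. Let $u$ be a solution in $T(\xi,4Kr)$ with zero Neumann data and $\fint_{T_{4Kr}}|\nabla u|^2\le1$. Then there is $g$ with mean zero, vanishing outside $\Delta_{\Lambda r}\setminus\Delta_r$, such that
\[
\|g\|_\infty\le C_\nu,\qquad\Big(\fint_{T_r}|\nabla(u-u_g)|^2\Big)^{1/2}\le\nu .
\]
\end{lemma}

It allows us to localize the Neumann estimate and then to raise its exponent.

\begin{lemma}\label{lem:local}
There is $\eps_0>0$, depending only on $\Omega$ and the ellipticity constant, such that the following holds if $\osc(A)<\eps_0$ and $(N)^L_p$ is solvable. There are $q>p$ and $K_1,r_1>0$ such that, for $r\le r_1$, every solution $u$ in $T(\xi,K_1r)$ with bounded Neumann data $g$ satisfies
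\begin{equation}\label{eq:local}
\Big(\fint_{\Delta_r}N_r(\nabla u)^q\Big)^{1/q}\lesssim\fint_{T_{K_1r}}|\nabla u|+\|g\|_{L^\infty(\Delta_{K_1r})} .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
One direction is Proposition \ref{prop:FL}(i). Assume $(N)^L_p$. Let $F\in L_c^\infty(\Omega;\R^n)$ and $v=v_F-\fint_{\partial\Omega}v_F\,d\sigma$. Since $|\fint_\Omega v|\lesssim\|Nv\|_{p'}$, it suffices to estimate $Nv$. By \eqref{eq:duality} we have to show
\begin{equation}\label{eq:goal}
\Big|\int_\Omega vh\Big|\lesssim\|\cA F\|_{p'}\|\cA h\|_p\qquad\text{for }h\in L_c^\infty(\Omega).
\end{equation}

Write $h$ as a finite sum $\sum h_Q$ with $|h_Q|\le|h|1_{U_Q}$, and put
\[
b_Q=l(Q)[h]_Q,\qquad g_Q=\frac{1_Q}{\sigma(Q)}\int_\Omega h_Q,\qquad g=\sum g_Q-\fint_{\partial\Omega}\sum g_Q\,d\sigma .
\]
Then $|g_Q|\lesssim b_Q1_Q$, so $\|g\|_p\lesssim\|\cA h\|_p$. Let $w_Q\in W^{1,2}(\Omega)$ solve
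\[
\int_\Omega A\nabla w_Q\cdot\nabla\varphi=\int_\Omega h_Q\varphi-\int_{\partial\Omega}g_Q\varphi\,d\sigma\qquad\text{for all }\varphi\in W^{1,2}(\Omega).
\]
This is possible because the right side vanishes on constants. By \eqref{eq:adjoint},
\[
\int_\Omega vh=\int_\Omega F\cdot\nabla u_g+\sum_Q\int_\Omega F\cdot\nabla w_Q .
\]
The first term satisfies \eqref{eq:goal}, by \eqref{eq:duality} and $(N)^L_p$. It remains to prove
\begin{equation}\label{eq:sum}
\Big\|\sum_QN(\nabla w_Q)\Big\|_p\lesssim\|\cA h\|_p .
\end{equation}

Fix $Q$ and $x_Q\in Q$, and let $l=l(Q)$. From \eqref{eq:poincare} we get $\|\nabla w_Q\|_2\lesssim b_Ql^{n/2}$. We claim that
\begin{equation}\label{eq:decay}
\Big(\frac1{R^n}\int_{\Omega\setminus B(x_Q,R)}|\nabla w_Q|^2\Big)^{1/2}\lesssim b_Q\Big(\frac lR\Big)^{n-1+\gamma}\qquad\text{for all }R>0 .
\end{equation}
For $R\le6Kl$ this follows from the energy bound. Otherwise let $H$ be a vector field supported in $\Omega\setminus B(x_Q,R)$ with $\|H\|_2=1$. By \eqref{eq:moser} and \eqref{eq:poincare}, the oscillation of $v_H$ on $T(x_Q,3Kl)$ is at most $C(l/R)^\gamma R^{1-n/2}$. Hence
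\[
\Big|\int H\cdot\nabla w_Q\Big|=\Big|\int h_Qv_H-\int g_Qv_H\,d\sigma\Big|\lesssim b_Ql^{n-1}(l/R)^\gamma R^{1-n/2},
\]
which is \eqref{eq:decay}.

Let $E_0=\Delta(x_Q,2l)$ and $E_j=\Delta(x_Q,2^{j+1}l)\setminus\Delta(x_Q,2^jl)$ for $j\ge1$. We claim that
\begin{equation}\label{eq:annuli}
\Big(\frac1{(2^jl)^{n-1}}\int_{E_j}N(\nabla w_Q)^q\Big)^{1/q}\lesssim b_Q2^{-j(n-1+\gamma)} .
\end{equation}
Put $r=c\,2^jl$, where $c>0$ is independent of $Q$ and $j$. If $c$ is small and $x\in E_j$, then $r\le r_1$ and $T(x,K_1r)$ misses $U_Q$. For $j\ge1$ it also misses $B(x_Q,2^{j-1}l)$. The datum $g_Q$ vanishes on $\Delta(x,K_1r)$ unless $j\lesssim1$. Cover $E_j$ by boundedly many such balls $\Delta(x,r)$. Lemma \ref{lem:local}, with \eqref{eq:decay} or the energy bound, gives \eqref{eq:annuli} for $N_r$ in place of $N$. If $l(Q')>r$, then $U_{Q'}$ lies outside $B(x_Q,l(Q')/K)$, and \eqref{eq:decay} bounds $[\nabla w_Q]_{Q'}$ by the right side of \eqref{eq:annuli}. This proves the claim.

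For $0\le\psi\in L^{p'}(\sigma)$, H\"older's inequality on each $E_j$ now gives
\[
\sum_Q\int N(\nabla w_Q)\psi\,d\sigma\lesssim\sum_Qb_Q\sigma(Q)\sum_{j\ge0}2^{-j\gamma}\inf_QM_{q'}\psi\lesssim\int\cA h\;M_{q'}\psi\,d\sigma .
\]
Since $q'<p'$, the operator $M_{q'}$ is bounded on $L^{p'}$, and \eqref{eq:sum} follows.
\end{proof}

\subsection{Runge approximation (Proof of Lemma \ref{lem:runge})}

We rescale so that $\xi=0$ and $r=1$, and put $E=\Delta_\Lambda\setminus\Delta_1$. We first show that for every $\nu>0$, if $\osc(A;0,\Lambda)$ is small enough, then
\begin{equation}\label{eq:smallness}
\int_{T_4\setminus T_{3/2}}|v|\le\nu\|F\|_2+C_\nu\int_E|v|\,d\sigma
\end{equation}
whenever $F\in L^2$ is supported in $T_1$ and $v-v_F$ is constant.

Suppose not. Then there are rescaled copies $\Omega_j$ of $\Omega$, matrices $A_j$ with the given ellipticity constant and $\osc(A_j;0,\Lambda)\to0$, and $F_j,v_j$ that violate \eqref{eq:smallness} with $C_\nu=j$. By \eqref{eq:poincare} and the energy estimate,
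\[
\int_{T_\Lambda}|v_j|\lesssim\|F_j\|_2+\int_{E_j}|v_j|\,d\sigma .
\]
For large $j$ we may therefore normalize $\|F_j\|_2=1$, and then $\int_{E_j}|v_j|\,d\sigma\to0$.

Let $\mathcal R=\{1<|X|<\Lambda/2\}$ and $\Phi\in C_c^1(\mathcal R;\R^n)$. Integrate by parts against the cut-off $\min(1,(\delta/\rho-1)_+)$, and apply \eqref{eq:poincare} with $m=1$ on boundary balls of radius $4\rho$. For small $\rho$, the term containing the gradient of the cut-off is at most
\[
C\|\Phi\|_\infty\Big(\int_{E_j}|v_j|\,d\sigma+\int_{T_\Lambda\cap\{\delta<C\rho\}}|\nabla v_j|\Big).
\]
Letting $\rho\to0$, we get
\[
\Big|\int_{\Omega_j}\Div(v_j\Phi)\Big|\lesssim\|\Phi\|_\infty\int_{E_j}|v_j|\,d\sigma .
\]
Thus, in $\mathcal R$, the gradient of $V_j:=1_{\Omega_j}v_j$ differs from $1_{\Omega_j}\nabla v_j$ by a measure whose mass tends to zero. The fields $1_{\Omega_j}\nabla v_j$ are bounded in $L^2$. By compactness in $BV$, along a subsequence $V_j\to V$ in $L^1_{\mathrm{loc}}(\mathcal R)$ and $1_{\Omega_j}\nabla v_j\rightharpoonup\nabla V$ in $L^2(\mathcal R)$.

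We may also assume that $\|A_j-A_\infty\|_{L^2(T_\Lambda)}\to0$ for a constant elliptic matrix $A_\infty$. Passing to the limit in \eqref{eq:adjoint} with $\varphi\in C_c^\infty(\mathcal R)$ gives $\Div(A_\infty^T\nabla V)=0$ in $\mathcal R$. So $V$ is real analytic in the connected set $\mathcal R$. Each $V_j$ vanishes on a ball of radius $2$ in $B(0,\Lambda/2)$, and along a subsequence these balls converge. Hence $V$ vanishes on a nonempty open subset of $\mathcal R$, and so $V=0$. This contradicts $\int_{3/2<|X|<4}|V|\ge\nu$ and proves \eqref{eq:smallness}.

Now let $u$ be as in the lemma, normalized by $\fint_{T_4}u=0$. Let $\chi\in C_c^\infty(B(0,3))$ equal $1$ on $B(0,2)$. For $F$ and $v$ as above, test \eqref{eq:adjoint} with $\chi u$ and the equation for $u$ with $\chi v$:
\[
\int F\cdot\nabla u=\int_\Omega\big(uA\nabla\chi\cdot\nabla v-vA\nabla u\cdot\nabla\chi\big).
\]
By \eqref{eq:poincare}, and by \eqref{eq:moser} on balls of radius $1/4$, the right side is bounded by $C\int_{T_4\setminus T_{3/2}}|v|$. Using \eqref{eq:smallness} and renaming $\nu$, we obtain
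\[
\Big|\int F\cdot\nabla u\Big|\le\nu\|F\|_2+C_\nu\|v\|_{L^1(E)} .
\]
The pairs $(F,v|_E)$ form a linear subspace of $L^2(T_1)\times L^1(E)$. The Hahn--Banach theorem provides $H$ and $g$ with $\|H\|_{L^2(T_1)}\le\nu$, $\|g\|_{L^\infty(E)}\le C_\nu$ and
\[
\int F\cdot\nabla u=\int F\cdot H+\int_Egv\,d\sigma .
\]
The choice $F=0$, $v=1$ shows that $g$ has mean zero. Then $\int gv\,d\sigma=\int F\cdot\nabla u_g$ by \eqref{eq:weak} and \eqref{eq:adjoint}. Hence $\nabla(u-u_g)=H$ in $T_1$, and the lemma follows because $|T_1|\approx1$. \qed

\subsection{The local estimate (Proof of Lemma \ref{lem:local})}

\emph{Step 1: zero data and exponent $p$.} Let $\nu$ be a constant fixed below, and let $\eps_0=\eps_\nu$. Choose $r_0$ so that Lemma \ref{lem:runge} applies at all $\xi\in\partial\Omega$ and all $r\le r_0$. Put $b=1/(8K)$. For $\rho>0$ let $\Gamma$ be the least constant such that
\begin{equation}\label{eq:Gamma}
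\Big(\fint_{\Delta(\xi,br)}N^\rho_{br}(\nabla u)^p\Big)^{1/p}\le\Gamma\Big(\fint_{T(\xi,4Kr)}|\nabla u|^2\Big)^{1/2}
\end{equation}
for all $\xi$, all $r\le r_0$ and all solutions in $T(\xi,4Kr)$ with zero Neumann data. The left side only involves regions $U_Q\subset T(\xi,r/2)$. The truncation ensures that $\Gamma\lesssim(r_0/\rho)^{n/2}<\infty$.

Normalize the average on the right to be $1$, and write $u=u_g+u'$ with $g$ from Lemma \ref{lem:runge}. By $(N)^L_p$, the contribution of $u_g$ to the left side is at most $CC_\nu$. Since $g$ vanishes on $\Delta(\xi,r)$, the remainder $u'$ has zero Neumann data in $T(\xi,r)$.

Cover $\Delta(\xi,br)$ by boundedly many balls $\Delta(\xi_i,b^2r)$ centred in it. As $T(\xi_i,4Kbr)\subset T(\xi,r)$, we can apply \eqref{eq:Gamma} to $u'$ at $\xi_i$ with radius $br$. The cubes with $b^2r<l(Q)\le br$ satisfy $[\nabla u']_Q\lesssim\nu$ directly. Altogether
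\[
\Gamma\le CC_\nu+C_1\nu(1+\Gamma),
\]
where $C_1$ depends only on $\Omega$. We fix $\nu=1/(2C_1)$, which determines $\eps_0$. Then $\Gamma$ is bounded independently of $\rho$, and \eqref{eq:Gamma} holds with $N_{br}$ by monotone convergence.

By \eqref{eq:moser} and \eqref{eq:poincare}, solutions with zero data in $T_{2KR}$ satisfy
\[
\Big(\fint_{T_R}|\nabla u|^2\Big)^{1/2}\lesssim\fint_{T_{2KR}}|\nabla u| .
\]
This proves \eqref{eq:local} for $g=0$, with $q=p$ and with $K_0:=64K^3$ in place of $K_1$.

\medskip\noindent\emph{Step 2: bounded data.} For small $r$, let $\tilde g$ equal $g$ on $\Delta_{K_0r}$, a constant on $\Delta_{\Lambda K_0r}\setminus\Delta_{K_0r}$ and zero elsewhere, with the constant chosen so that $\tilde g$ has mean zero. Then $\|\tilde g\|_\infty\le\|g\|_\infty$. By $(N)^L_p$ and \eqref{eq:poincare},
\[
\|N(\nabla u_{\tilde g})\|_p\lesssim r^{(n-1)/p}\|g\|_\infty,\qquad\|\nabla u_{\tilde g}\|_2\lesssim r^{n/2}\|g\|_\infty .
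\]
Step 1 applied to $u-u_{\tilde g}$ gives \eqref{eq:local} with $q=p$ and $K_0$ for all bounded data.

\medskip\noindent\emph{Step 3: a larger exponent.} Let $K_1=3K_0$ and $f=N_r(\nabla u)+\|g\|_\infty$. For a large constant $K_2$, consider $x\in\Delta(\xi,2r)$ and $r'\le r/K_2$. Summing over Whitney regions gives
\[
\fint_{T(x,K_0r')}|\nabla u|\lesssim\fint_{\Delta(x,K_2r')}f .
\]
If $Q$ meets $\Delta(x,r')$ and $r'<l(Q)\le r$, then $Q\cap\Delta(x,K_2r')$ contains a dyadic cube of side length comparable to $r'$. On that cube $f\ge[\nabla u]_Q$, so $[\nabla u]_Q\lesssim\fint_{\Delta(x,K_2r')}f$ as well. Step 2 controls the smaller cubes, and therefore
\[
\Big(\fint_{\Delta(x,r')}f^p\Big)^{1/p}\lesssim\fint_{\Delta(x,K_2r')}f .
\]
For a weak reverse H\"older inequality of this kind, the local Gehring lemma on doubling metric spaces \cite{ZG} gives $q>p$ with
\[
\Big(\fint_{\Delta_r}f^q\Big)^{1/q}\lesssim\Big(\fint_{\Delta_{3r}}f^p\Big)^{1/p}.
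\]
Step 2 at radius $3r$ bounds the right side as in \eqref{eq:local}. \qed

\appendix
\section{Appendix}

\subsection{A Pli\'s--Miller construction}

We use coordinates $(x,t,\rho)$ on $\T^2\times[0,\infty)$, and write $(\Div W)_i=\sum_j\partial_jW_{ij}$. In Section \ref{sec:Z} the functions below are regarded as periodic in $t\in\R$. The alternation between two directions with increasing frequencies is the idea of \cite{Pl,Mi}. Property (iii) is what lets us vary the amplitude along $t$.

\begin{lemma}\label{lem:cascade}
There are $\rho_*>0$, Lipschitz functions $\Psi$ and $\vartheta$, and a Lipschitz antisymmetric matrix $W$ on $\T^2\times[0,\infty)$, all vanishing for $\rho\ge\rho_*$, such that with $\tau:=t+\vartheta$:
\begin{enumerate}[(i)]
\item at $\rho=0$ we have $\Psi=\cos x$, $\vartheta=0$, $W_{\rho x}=-\sin x$ and $W_{\rho t}=0$;
\item $(\nabla\Psi,\Div W)$ is an elliptic pair, and $\nabla\Psi\ne0$ almost everywhere in $\{\rho<\rho_*\}$;
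\item $(|\Psi|+|W|)|\nabla\tau|\lesssim|\nabla\Psi|$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ be one of the variables $x,t$, and let $m\in\{1,2\}$. For positive functions $f,g$ of $\rho$ with negative derivatives, let $\mathcal M_{y,m}(f,g)$ be the couple $(\Psi,W)$ given by
\[
\Psi=f\cos my,\qquad W_{\rho y}=-W_{y\rho}=-\frac gm\sin my,
\]
with all other entries of $W$ zero. Then $\nabla\Psi$ has no zeros, and
\begin{equation}\label{eq:mode}
(\Div W)_\rho=\frac g{|f'|}\,\partial_\rho\Psi,\qquad(\Div W)_y=\frac{|g'|}{m^2f}\,\partial_y\Psi .
\end{equation}
So $(\nabla\Psi,\Div W)$ is an elliptic pair on compact intervals of $\rho$.

Put $\mathcal M_1=\mathcal M_{x,1}(e^{-\rho},e^{-\rho})$ and $\mathcal M_2=\mathcal M_{t,2}(e^{-\rho/2},\frac12e^{-\rho/2})$. For a small $a>0$, and then a large $P$, define the first block by
\[
(\Psi^0,W^0)=\begin{cases}
\mathcal M_1+a\rho\,\mathcal M_2,&0\le\rho\le1,\\
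\mathcal M_1+a\mathcal M_2,&1\le\rho\le P,\\
(P+1-\rho)\mathcal M_1+a\mathcal M_2,&P\le\rho\le P+1,\\
\mathcal M_{t,2}(f,g),&P+1\le\rho\le P+2 .
\end{cases}
\]
In the last line, with $d:=ae^{-(P+1)/2}/8\le1/4$, the function $f$ decreases linearly from $8d$ to $d$, and $g$ from $4d$ to $2d$. This makes $(\Psi^0,W^0)$ Lipschitz.

On the first interval we have a small $C^1$ perturbation of $\mathcal M_1$. On the third we have a relatively small $C^1$ perturbation of $a\mathcal M_2$, provided $e^{-P/2}\ll a$. On these two intervals and on the fourth, the pair is therefore elliptic and $\nabla\Psi^0$ has no zeros. On the second interval \eqref{eq:mode} gives
\[
\Div W^0=\operatorname{diag}(1,\tfrac1{16},1)\,\nabla\Psi^0 ,
\]
so the pair is elliptic there too. A critical point of $\Psi^0$ must satisfy $\sin x=\sin2t=0$ and $e^{-\rho/2}=a/2$. Thus there are finitely many, and they are interior points of the block.

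For $y\in\{x,t\}$ choose a smooth function $\vartheta_y$, supported in small balls around the critical points, such that $y+\vartheta_y$ is locally constant near each of them. By compactness,
\begin{equation}\label{eq:lower}
|\nabla\Psi^0|\gtrsim1\qquad\text{wherever }\nabla(y+\vartheta_y)\ne0 .
\end{equation}

Now let $\rho_*=2(P+2)$ and $\rho_j=(1-2^{-j})\rho_*$. For $\rho_j\le\rho\le\rho_{j+1}$ set
\[
X_j=2^j(x,t,\rho-\rho_j)\ \text{ if $j$ is even},\qquad X_j=2^j(t,x,\rho-\rho_j)\ \text{ if $j$ is odd}.
\]
On this block define $\Psi=d^j\Psi^0(X_j)$ and $W=d^jW^0(X_j)$, where for odd $j$ the indices $x$ and $t$ of $W^0$ are interchanged. Put $\vartheta=2^{-j}\vartheta_t(X_j)$ for even $j$ and $\vartheta=2^{-j}\vartheta_x(X_j)$ for odd $j$.

The first block ends with $\Psi=d\cos2t$ and $W_{\rho t}=-d\sin2t$, and the second begins with the same values. By scaling, all blocks match. The gradients of $\Psi$ and $W$ in block $j$ are $O((2d)^j)$, so the extensions by zero are Lipschitz. The same holds for $\vartheta$.

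Property (i) is read off from the first block, and (ii) is invariant under the rescalings. Finally, in block $j$ we have $|\Psi|+|W|\lesssim d^j$ and $|\nabla\tau|\lesssim1$, while \eqref{eq:lower} gives $|\nabla\Psi|\gtrsim(2d)^j$ wherever $\nabla\tau\ne0$. This proves (iii).
\end{proof}

\end{document}
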